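\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
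\newcommand{\hT}{\widehat{\mathbb{T}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}

\title{Quantum periods and refined curve counting on local Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a local Calabi-Yau 3-fold obtained from a graded noncommutative crepant resolution, for example the $G$-Hilbert scheme of any finite subgroup $G\subset \mathrm{SL}_3(\C)$. We construct commuting Laurent polynomials in a quantum torus, as many as there are compact prime divisors on $X$. Their coefficients count rank one modules over curves on the noncommutative resolution. We prove that the quantum periods of this integrable system are the derivatives of the Nekrasov-Shatashvili free energy, which counts one dimensional sheaves on $X$. The identity is exact in the quantization parameter. Neither a toric structure nor a mirror curve is used.
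\end{abstract}

\section{Introduction}

\subsection{Motivation}
A Calabi-Yau 3-fold which contains $\mathbb{P}^2$ is derived equivalent to the orbifold obtained by contracting the plane. Toda~\cite{Tod} asked what this equivalence, and the spherical twist along the plane, imply for curve counting. His answer is a recursion for stable pair invariants whose coefficients count two dimensional sheaves. He left open the problem of finding the structure behind it.

String theory suggests what this structure should be. A non-compact Calabi-Yau 3-fold is expected to give a quantum integrable system, with one Hamiltonian for each compact prime divisor. The periods of the system should compute the Nekrasov-Shatashvili (NS) limit of the refined curve counts~\cite{NS}, \cite{MM}, \cite{ACDKV}. For a toric 3-fold there are explicit candidates, namely the quantized mirror curve and the dimer Hamiltonians of Goncharov-Kenyon~\cite{GK}, \cite{FHM}. For a general 3-fold, such as a crepant resolution of $\C^3/G$ with $G$ non-abelian~\cite{TW}, there is no mirror curve to start from. So the prediction has two parts.

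\begin{question}\label{quest}
\begin{enumerate}
\item[(i)] Does a local Calabi-Yau 3-fold, not necessarily toric, carry a quantum integrable system?
\item[(ii)] Do the periods of this system compute its refined curve counts?
\end{enumerate}
\end{question}

We answer both parts for all 3-folds which arise from graded noncommutative crepant resolutions. The Hamiltonians come from one side of the derived equivalence and the periods from the other. The wall-crossing between the two sides is the passage to action-angle variables.

\subsection{Main result}
Let $\Lambda$ be the Jacobi algebra of a graded quiver with potential. Suppose that it is a noncommutative crepant resolution of a Gorenstein 3-fold singularity $Y$ (see Assumption~\ref{assum}). Let $X\to Y$ be a crepant resolution given by a moduli space of stable $\Lambda$-modules, and let $g$ be the number of compact prime divisors on $X$. The quotients $\C^3/G$ for finite $G\subset\mathrm{SL}_3(\C)$, the Gorenstein toric singularities and the anticanonical cones over del Pezzo surfaces all occur as $Y$.

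The refined Donaldson-Thomas (DT) invariants of one dimensional sheaves of curve class $\beta$ are periodic in the Euler characteristic. Let $\overline{N}_{\beta}(y)$ be their mean value. The \emph{NS free energy} and its derivative along a divisor $D$ are
\begin{align*}
F=\sum_{\beta>0}\frac{\overline{N}_{\beta}(y)}{y-y^{-1}}x^{\beta}, \qquad
\partial_D F=\sum_{\beta>0}(D\cdot\beta)\frac{\overline{N}_{\beta}(y)}{y-y^{-1}}x^{\beta}.
\end{align*}

We work in a quantum torus $\T$ with product $x^{\gamma}x^{\gamma'}=y^{\chi(\gamma,\gamma')}x^{\gamma+\gamma'}$. Its lattice is generated by the dimension vectors of the quiver and by $g$ auxiliary curve classes, and the class of a point is set to zero. The form $\chi$ has rank $2g$. The monomials of curve classes commute, and serve as exponentiated action variables. The monomials of two dimensional classes serve as angle variables.

A \emph{normal form} of $H_1,\dots,H_g\in\T$ is a formal series $U$ such that each $U^{-1}H_jU$ depends on the actions alone. Then $U^{-1}x^{\gamma}U$ expresses the coordinate $x^{\gamma}$ in action-angle variables. Tensoring by $\oO_X(D)$, for a compact divisor $D$, shifts the angles by a monomial in the actions. The \emph{quantum period} along $D$ generates the correction to this shift which makes all the coordinates periodic (Definition~\ref{def:period}). It depends only on the $H_j$. This is the quantum version of the fact that the derivatives of the dual actions span the period lattice of a Liouville torus.

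\begin{thm}\emph{(Theorem~\ref{thm:ham}, Theorem~\ref{thm:period})}\label{thm:intro}
There exist $H_1,\dots,H_g\in\T$, with coefficients in $\Z[y^{\pm1}]$, which have the following properties.
\begin{enumerate}
\item[(i)] They commute, they are algebraically independent over the center of $\T$, and they have a normal form. The coefficients of $H_j$ are refined counts of torsion free $\Lambda$-modules of rank one over a curve.
\item[(ii)] For every compact effective divisor $D$, the quantum period along $D$ exists and equals $\partial_DF$.
\end{enumerate}
\end{thm}

In particular, finitely many Laurent polynomials in $y$, defined on the orbifold side, determine $\overline{N}_{\beta}(y)$ for every $\beta$ which has non-zero intersection number with some compact divisor. For local $\mathbb{P}^2$ the construction gives the usual three-term quantum mirror curve (Example~\ref{exam:P2}).

The theorem has the following limits. It is an identity of formal series in the curve classes, and says nothing about spectra of operators on a Hilbert space. We take the action-angle definition of quantum periods as our definition. We do not compare it with WKB integrals in the toric case, and we do not identify our Hamiltonians with those of~\cite{GK}. Crepant resolutions without a tilting bundle are not covered, so for them Question~\ref{quest} is not answered here.

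\subsection{Related works}
The relation between quantum periods and the NS free energy was proposed in~\cite{NS}, \cite{MM} for gauge theories and in~\cite{ACDKV} for local Calabi-Yau 3-folds. Tests for toric 3-folds can be found in~\cite{ACDKV}, \cite{FHM}. Spectral curves for some non-toric gauge theories are studied at the classical level in~\cite{BO}. Constant term formulas for the periods of the action variables are treated in~\cite{CGG}, \cite{Hua}.

The closest mathematical results concern del Pezzo surfaces. Bousseau~\cite{Bou1}, \cite{Bou2} computed the NS free energy of local $\mathbb{P}^2$ from a scattering diagram of stability conditions. Gr\"afnitz-Ruddat-Zaslow-Zhou~\cite{GRZZ} related the quantum mirror maps of toric del Pezzo surfaces to theta functions of such diagrams. These arguments use an explicit surface and a single Hamiltonian. In Theorem~\ref{thm:intro} the number of compact divisors is arbitrary, and we need no description of them.

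A general connection between DT wall-crossing and integrable systems was proposed by Kontsevich-Soibelman~\cite{KS2}. Our use of theta functions is inspired by Fock's solution of the dimer system~\cite{Foc}, and by the conjecture of Bershtein-Gavrylenko-Marshakov~\cite{BGM} that cluster variables are Fourier series of partition functions. The tilting in Section~\ref{sec:wall} follows~\cite{Bri}, \cite{BM} and \cite[Section~4]{Tod}.

\subsection{Ideas behind the proof of Theorem~\ref{thm:intro}}
The category of complexes supported on the central fiber of $X\to Y$ has two t-structures of interest. The heart of the first consists of $\Lambda$-modules of finite length. The heart of the second is a tilt of the category of sheaves, and corresponds to the large volume limit. We show that the difference between them is recorded by a series $U$ which is polynomial, at each order, in the variable of the point class. So this variable can be set to $1$.

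We then adjoin one more object to the category, and count its modifications along the central fiber which are pure for a given t-structure. Whatever object is adjoined, the two counts are conjugate by the same $U$.

First we adjoin a curve which crosses the central fiber. On the module side its pure modifications are lattices over an order in a matrix algebra. They have finitely many classes modulo the point class, and we get a Laurent polynomial $H$. On the sheaf side they are one dimensional sheaves, so $U^{-1}HU$ involves curve classes only. This gives (i).

Next we adjoin a projective $\Lambda$-module $P$. On the module side it has a single pure modification. On the sheaf side the twists $P(D)$ by all compact divisors appear, as Toda observed for $P=\oO_X$. The resulting series is a theta function, whose multiplier is the wall-crossing factor of one dimensional sheaves. Each coordinate $U^{-1}x^{\gamma}U$ is a ratio of two such theta functions. This gives (ii).

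\subsection{Plan of the paper}
Section~\ref{sec:derived} sets up the geometry and constructs the curves. Section~\ref{sec:DT} defines the free energy and the quantum periods. Section~\ref{sec:wall} constructs $U$ and proves the wall-crossing formula. Section~\ref{sec:comp} proves Theorem~\ref{thm:intro}.

\subsection{Notation and convention}
We work over $\C$. The extension closure of a set of objects $S$ is written $\langle S\rangle$. For a torsion class $\pP$ in an abelian category, $\pP^{\perp}$ is its torsion free class. In a noetherian abelian category, any subcategory closed under quotients and extensions is a torsion class. The cohomology sheaves of a complex $E$ are $\hH^i(E)$.

\section{Derived category of local Calabi-Yau 3-folds}\label{sec:derived}

\subsection{Noncommutative crepant resolutions}
Let $Q$ be a finite quiver whose arrows have positive degrees, and let $W$ be a homogeneous potential. Let $\Lambda$ be its Jacobi algebra.

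\begin{assum}\label{assum}
The Ginzburg dg algebra of $(Q,W)$ is quasi-isomorphic to $\Lambda$. The center $R$ of $\Lambda$ is a normal Gorenstein domain of dimension three, and $\Lambda=\End_R(\bigoplus_{i\in Q_0}M_i)$ is a noncommutative crepant resolution of $R$ in the sense of~\cite{VdB}, with $M_0=R$.
\end{assum}

This holds for McKay quivers of finite subgroups of $\mathrm{SL}_3(\C)$~\cite{Gin}, for consistent dimer models~\cite{Bro}, and for geometric helices on del Pezzo surfaces~\cite{BS}.

Set $Y=\Spec R$, $\Gamma=\Z^{Q_0}$ and $\delta=(\rank M_i)\in\Gamma$. Fix a linear map $\theta\colon\Gamma\to\Z$ with $\theta(\delta)=0$, and with $\theta(\gamma)\ne0$ for $0<\gamma<\delta$. A module of dimension vector $\delta$ is \emph{$\theta$-stable} if $\theta$ is positive on its proper non-zero submodules. By~\cite{BKR} and \cite[Section~6]{VdB}, the main component of the moduli space of such modules is a projective crepant resolution $f\colon X\to Y$. Moreover the dual $V=\bigoplus V_i$ of the universal module gives an equivalence
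\begin{align*}
\RHom(V,-)\colon D^b\Coh(X)\stackrel{\sim}{\to}D^b(\mathrm{mod}\,\Lambda).
\end{align*}
We identify these two categories. Then each $\oO_x$ is a $\theta$-stable module. By the GIT construction of $X$, the class $\omega=\sum\theta_i c_1(V_i^{\vee})$ is ample. The grading gives a $\C^{\ast}$-action on $X$, and there is a homogeneous nowhere vanishing 3-form $\Omega$.

Let $p\in Y$ be the vertex and $X_p=f^{-1}(p)$. Let $D_1,\dots,D_g$ be the two dimensional components of $X_p$. We assume $g\ge1$, since otherwise Theorem~\ref{thm:intro} is empty. Let $\dD\subset D^b\Coh(X)$ be the subcategory of complexes supported on $X_p$. It has two hearts,
\begin{align*}
\aA=\langle S_i : i\in Q_0\rangle, \qquad \Coh_p=\dD\cap\Coh(X),
\end{align*}
where the $S_i$ are the simple modules at the vertices. We write $\Coh_{\le1}\subset\Coh_p$ for the sheaves of dimension at most one.

\subsection{Grothendieck groups}
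We have $K(\dD)=\Gamma$, and the class of $E$ is $(\chi(V_i,E))_i$. The Euler form $\chi$ is skew-symmetric on $\Gamma$, and $\delta$ lies in its radical. We set
\begin{align*}
d(E)=\chi(V,E), \qquad r(E)=\omega^2\cdot\ch_1(E).
\end{align*}
On $\aA$ the function $d$ is the total dimension. By the Riemann-Roch theorem there is a class $\eta$ of codimension two with
\begin{align}\label{eq:theta}
\theta(E)=\omega\cdot\ch_2(E)+\eta\cdot\ch_1(E).
\end{align}
In particular $\theta>0$ on one dimensional sheaves.

Let $\Gamma_1$ be the kernel of $\ch_1\colon\Gamma\to\bigoplus\Z D_j$. It is generated by $\Coh_{\le1}$, and $\Gamma_1/\Z\delta$ is the lattice of \emph{curve classes}. If $\gamma\in\Gamma_1$ has curve class $\beta$, then
\begin{align}\label{eq:RR}
\chi(\gamma,\gamma')=\beta\cdot\ch_1(\gamma'), \qquad \gamma\otimes L=\gamma+(L\cdot\beta)\delta
\end{align}
for all $\gamma'\in\Gamma$ and $L\in\Pic(X)$.

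\subsection{Test curves}
We shall count sheaves on curves which leave $X_p$. To obtain compact supports, we close these curves up at infinity.

\begin{defi}\label{def:test}
A \emph{test curve} is a pair $(X',C)$. Here $X'$ is a smooth quasi-projective 3-fold which contains $X$ as an open subset, and on which $\Omega$ extends without zeros or poles. The curve $C\subset X'$ is smooth, connected and projective, and satisfies the following conditions.
\begin{enumerate}
\item[(a)] The generic point of $C$ lies in the open subset of $X$ where $f$ is an isomorphism.
\item[(b)] The Hilbert scheme of $X'$ is smooth at $C$.
\item[(c)] Some line bundle on $X'$ is trivial on $X$ and has positive degree on $C$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:test}
There are test curves $(X_j',C_j)$, $1\le j\le g$, such that the matrix $(C_j\cdot D_i)$ is non-degenerate.
\end{lem}
\begin{proof}
After passing to a quotient of $\C^{\ast}$, we may assume that it acts effectively on $X$. Let $s$ be a coordinate of weight one on $\mathbb{A}^1$, and set
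\begin{align*}
\overline{X}=\big((X\times\mathbb{A}^1)\setminus(X_p\times\{0\})\big)/\C^{\ast}.
\end{align*}
This is a GIT quotient, projective over $\Proj R[s]$, with quotient singularities. It is the union of $X$ and the prime divisor $B=\{s=0\}$. The weight $a$ of $\Omega$ is positive, because $R$ has rational singularities, and $\Omega$ has a pole of order $a+1$ along $B$. Hence $-K_{\overline{X}}=(a+1)B$ is nef and big. Let $X^+\subset\overline{X}$ be the image of the locus where the action is free. It is smooth, and its complement has codimension at least two.

Take very ample Cartier divisors $\Sigma_1$, $\Sigma_2$ with $\Sigma_2-\Sigma_1$ ample, and general sections $\sigma_1$, $\sigma_2$ of them. Let $u$ be the tautological section on the total space of $\oO_{X^+}(\Sigma_1+K_{\overline{X}})$. In this total space we set
\begin{align*}
X'=\{us^{a+1}=\sigma_1\}, \qquad C=X'\cap\{u=\sigma_2=0\}.
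\end{align*}
The 3-fold $X'$ is smooth and contains $X$ as the locus $s\ne0$. By adjunction, $\Omega$ trivializes its canonical bundle. The curve $C$ is isomorphic to the general complete intersection $\{\sigma_1=\sigma_2=0\}$, which lies in $X^+$. Thus (a) holds, and $\oO(B)$ gives (c).

The normal bundle of $C$ in $X'$ is $\oO_C(\Sigma_1+K_{\overline{X}})\oplus\oO_C(\Sigma_2)$. By Kawamata-Viehweg vanishing, nef line bundles on $\overline{X}$ have no higher cohomology, and $H^2(\oO(-\Sigma_1))=0$. The Koszul complex and Serre duality then show that all sections of the two summands extend to $\overline{X}$. So every first order deformation of $C$ is realized by varying the equations $u=\sigma_2=0$. This proves (b).

Finally let $A$ be ample on $\overline{X}$. For $C_j$ we take $\Sigma_1$ proportional to $A$ and $\Sigma_2$ proportional to $kA-D_j$, with $k\gg0$. The matrix $(A\cdot D_i\cdot D_j)$ is negative definite, since the $D_i$ cut out contracted curves on a general surface of class proportional to $A$. Hence $(kA^2\cdot D_i-A\cdot D_i\cdot D_j)$ is non-degenerate for all but finitely many $k$.
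\end{proof}

We fix such curves. For each $j$ we adjoin to $\Gamma$ a free generator $e_j$, which stands for $\oO_{C_j}$, and set
\begin{align*}
\chi(e_j,\gamma)=C_j\cdot\ch_1(\gamma), \quad \chi(e_i,e_j)=0, \quad \theta(e_j)=0, \quad \ch_1(e_j)=0.
\end{align*}
Let $\overline{\Gamma}=(\Gamma\oplus\bigoplus\Z e_j)/\Z\delta$, and let $\overline{\Gamma}_1\subset\overline{\Gamma}$ be the kernel of $\ch_1$. By (\ref{eq:RR}) the sublattice $\overline{\Gamma}_1$ is isotropic of corank $g$. By Lemma~\ref{lem:test} the $e_j$ are independent modulo the radical. So $\chi$ has rank $2g$ on $\overline{\Gamma}$.

\section{Refined DT invariants and quantum periods}\label{sec:DT}

\subsection{The integration map}
The quantum torus of a lattice with a skew form $\chi$ is the $\mathbb{Q}(y)$-algebra with basis $x^{\gamma}$ and product
\begin{align*}
x^{\gamma}x^{\gamma'}=y^{\chi(\gamma,\gamma')}x^{\gamma+\gamma'}.
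\end{align*}
Its \emph{$\theta$-completion} consists of the series which have finitely many terms with $\theta\le c$, for each $c$. It is a domain. The \emph{leading term} of a series is its part of lowest $\theta$-degree.

We use motivic DT theory for two kinds of 3-Calabi-Yau categories. These are complexes with compact support on a quasi-projective Calabi-Yau 3-fold, and finite dimensional dg modules over a Ginzburg algebra. In both cases the objects without negative self-extensions form a $(-1)$-shifted symplectic Artin stack $\mM$~\cite{BD}. The two structures on $\dD$ agree up to a scalar, because Calabi-Yau structures on $\Lambda$ differ by units of $R$. A scalar does not affect what follows.

An \emph{orientation} of a family of objects is a constructible square root of $\det\RHom(E,E)$. For a family of triangles $A\to E\to B$, Serre duality gives
\begin{align*}
\det\RHom(E,E)\cong\det\RHom(A,A)\otimes\det\RHom(B,B)\otimes\det\RHom(B,A)^{\otimes2}.
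\end{align*}
Orientations of the three terms are \emph{compatible} if this isomorphism has a constructible square root.

Let $\uU$ be an oriented bounded constructible family. We integrate the motivic vanishing cycle of $\mM$ over $\uU$, as in~\cite{KS}, \cite{BBBJ}. We then take the weight polynomial, with $\mathbb{L}^{1/2}\mapsto y$, and record the class $\gamma$ by $x^{\gamma}$. The result is an element $I(\uU)$ of the quantum torus. Where $\mM$ is smooth and oriented by its canonical bundle, the integrand is $y^{-\dim\mM}$. Thus a spherical object contributes $x^{\gamma}/(y-y^{-1})$.

\begin{thm}\emph{(\cite[Theorem~8]{KS}, \cite{Le}; see also \cite{Bu})}\label{thm:KS}
Let $\uU$ and $\vV$ be bounded constructible families in the heart of a t-structure. Let $\uU\ast\vV$ be the stack of exact sequences $0\to A\to E\to B\to0$ with $A\in\uU$ and $B\in\vV$, regarded as a family of the objects $E$. If the three terms have compatible orientations, then $I(\uU\ast\vV)=I(\uU)I(\vV)$.
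\end{thm}

The triangulated category generated by the vertex simples of a quiver with potential has an orientation compatible with all triangles~\cite{KS}, \cite{Dav}. It is unique. Indeed, two such orientations differ by a constructible double cover which is multiplicative in triangles, and every family is constructibly an iterated extension of shifts of the simples. We always use this orientation on $\dD$. By uniqueness, the integrals on $\dD$ are unchanged under tensoring by a line bundle.

A class of objects is \emph{$\theta$-bounded} if, for each $c$, its members with $\theta\le c$ form a bounded constructible family. Its integral lies in the $\theta$-completion.

\subsection{The Nekrasov-Shatashvili free energy}
For $L\in\Pic(X)$ put $d_L(E)=d(E\otimes L^{-1})$. The quotient $d_L/\theta$ is a slope function on pure one dimensional sheaves in $\Coh_p$. Let $\mM^L(\gamma)$ be the stack of semistable sheaves of class $\gamma$. The quantum torus of $\Gamma_1$ is commutative, and we define $N^L_{\gamma}(y)$ by
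\begin{align}\label{eq:N}
1+\sum_{d_L(\gamma)/\theta(\gamma)=\lambda}I(\mM^L(\gamma))
=\exp\Bigg(\sum_{d_L(\gamma)/\theta(\gamma)=\lambda}\frac{N^L_{\gamma}(y)}{y-y^{-1}}x^{\gamma}\Bigg)
\end{align}
for each slope $\lambda$. We write $N_{\gamma}=N_{\gamma}^{\oO}$. Suppose that all the semistable sheaves of class $\gamma$ on $X$ are stable and supported on $X_p$, and that they form a smooth simply connected variety. Then $N_{\gamma}$ is its symmetrized Poincar\'e polynomial.

Let $\gG_L\subset\Coh_{\le1}$ be the torsion class of sheaves all of whose non-zero quotients have $d_L>0$. It contains the zero dimensional sheaves. We set
\begin{align}\label{eq:UL}
\gG''=\gG_{\oO}\cap\gG_L, \qquad \uU=\gG_{\oO}\cap(\gG'')^{\perp}, \qquad \uU'=\gG_L\cap(\gG'')^{\perp}.
\end{align}
The slopes $d/\theta$ and $d_L/\theta$ differ by at most a constant $b$. So a semistable sheaf of slope $d/\theta>b$ lies in $\gG''$, and the Harder-Narasimhan (HN) slopes of the objects of $\uU$ and $\uU'$ lie in $[-b,b]$. Hence $\uU$ and $\uU'$ are $\theta$-bounded, and we can define
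\begin{align*}
T_L=I(\uU)^{-1}I(\uU').
\end{align*}
The first assertion below is the refined analogue of~\cite[Theorem~6.16]{JS}.

\begin{lem}\label{lem:N}
We have $N^L_{\gamma}=N_{\gamma}=N_{\gamma\otimes L}$, and
\begin{align}\label{eq:logT}
(y-y^{-1})\log T_L=\sum_{d_L(\gamma)>0}N_{\gamma}x^{\gamma}-\sum_{d(\gamma)>0}N_{\gamma}x^{\gamma}.
\end{align}
\end{lem}
\begin{proof}
A pure sheaf in $\gG_{\oO}$ is uniquely an extension of an object of $\uU$ by a pure sheaf in $\gG''$. A sheaf in $(\gG'')^{\perp}$ is uniquely an extension of an object of $\gG_{\oO}^{\perp}$ by an object of $\uU$. The same statements hold for $\gG_L$ and $\uU'$. We apply Theorem~\ref{thm:KS} to these decompositions and to the HN filtrations, and take logarithms. This gives two expressions for $(y-y^{-1})\log T_L$, namely
\begin{align*}
\sum_{d_L>0}N^L_{\gamma}x^{\gamma}-\sum_{d>0}N_{\gamma}x^{\gamma}
=\sum_{d\le0}N_{\gamma}x^{\gamma}-\sum_{d_L\le0}N^L_{\gamma}x^{\gamma}.
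\end{align*}
Hence $N^L_{\gamma}=N_{\gamma}$, and (\ref{eq:logT}) follows. Tensoring by $L$ identifies $\mM^{\oO}(\gamma)$ with $\mM^L(\gamma\otimes L)$, so $N_{\gamma}=N^L_{\gamma\otimes L}$.
\end{proof}

By the lemma and (\ref{eq:RR}), the sequence $n\mapsto N_{\gamma+n\delta}$ is invariant under the shift by $L\cdot\beta$, for every $L$. Here $\beta$ is the curve class of $\gamma$. Let $\overline{N}_{\beta}$ be the mean value of this periodic sequence, and define $F$ and $\partial_DF$ as in the introduction.

For $L=\oO_X(D)$ we write $T_D=T_L$. We have $d_L(\gamma)=d(\gamma)-(D\cdot\beta)d(\delta)$. So (\ref{eq:logT}) has $\lvert D\cdot\beta\rvert$ consecutive terms of curve class $\beta$, with sign opposite to that of $D\cdot\beta$. Therefore
\begin{align}\label{eq:TF}
T_D|_{x^{\delta}=1}=\exp(-\partial_DF).
\end{align}

\subsection{Quantum periods}
This subsection is purely algebraic. Let $\T_1\subset\T$ be the quantum tori of $\overline{\Gamma}_1\subset\overline{\Gamma}$, and let $\hT_1\subset\hT$ be their $\theta$-completions. The algebra $\hT_1$ is commutative. Let $H_1,\dots,H_g\in\T$ be elements with leading terms $c_jx^{e_j}$, where $c_j\in\mathbb{Q}(y)$ is non-zero.

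\begin{defi}
A \emph{normal form} of $(H_j)$ is a series $U\in\hT$ with leading term $1$ such that $h_j=U^{-1}H_jU$ lies in $\hT_1$ for all $j$.
\end{defi}

\begin{lem}\label{lem:normal}
The $H_j$ commute if they have a normal form. In that case they are algebraically independent over the center of $\T$, the $h_j$ are unique, and $U$ is unique up to right multiplication by an element of $\hT_1$.
\end{lem}
\begin{proof}
The first assertion is clear. The center is spanned by the monomials in the radical of $\chi$. The leading terms of distinct monomials in the $H_j$ lie in distinct cosets of the radical, which gives the independence.

Let $U'$ be another normal form, and put $G=U^{-1}U'$. Then $h_jG=Gh_j'$, and the same equation holds for the part of $G$ with a given value $D$ of $\ch_1$. If this part is non-zero, then its leading term commutes with every $x^{e_j}$. So $C_j\cdot D=0$ for all $j$, and $D=0$. Hence $G\in\hT_1$ and $h_j=h_j'$.
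\end{proof}

The series $h_j$ express the Hamiltonians through the actions, so they give the quantum mirror map.

Let $D$ be a compact effective divisor. Let $\tau_D$ be the isometry of $\overline{\Gamma}$ which is $\otimes\oO_X(D)$ on $\Gamma$ and fixes the $e_j$. It is the identity on $\overline{\Gamma}_1$, and it adds the curve class $D\cdot\ch_1(\gamma)$ to a general $\gamma$. Put $\theta_D=\theta\circ\tau_D^{-1}$, and let $\hT^D$ be the $\theta_D$-completion of $\T$. Then $\tau_D$ gives an isomorphism $\hT\to\hT^D$. The series which lie in both completions form a ring $\hT\cap\hT^D$, which contains $\hT_1$.

We call $a'\in\hT^D$ a \emph{continuation} of $a\in\hT$ if there are $b,c\in\hT\cap\hT^D$ with $b\ne0$, $ba=c$ and $ba'=c$. In other words, $a$ and $a'$ are two expansions of one meromorphic function.

\begin{lem}\label{lem:cont}
An element of $\hT$ has at most one continuation.
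\end{lem}
\begin{proof}
The monoid $\{\theta\ge0,\ \theta_D\ge0\}$ is finitely generated, so the subalgebra of $\T$ which it spans is noetherian. Let $t=x^{\beta}$ for an effective curve class $\beta$. This is a normal element of the subalgebra. We obtain $\hT\cap\hT^D$ by completing $t$-adically and inverting $t$. Hence $\hT\cap\hT^D$ is a noetherian domain, and any two non-zero elements have a non-zero common left multiple. So two continuations can be defined by the same $b$, and then they are equal.
\end{proof}

\begin{defi}\label{def:period}
Let $U$ be a normal form of $(H_j)$. Let $\Pi_D\in\hT_1$ be a series whose monomials are non-central and have $\theta>0$. We call it the \emph{quantum period} of $(H_j)$ along $D$ if, for every $\gamma\in\Gamma$, the series
\begin{align*}
\exp(-\Pi_D)\,\tau_D(U^{-1}x^{\gamma}U)\exp(\Pi_D)
\end{align*}
is the continuation of $U^{-1}x^{\gamma}U$.
\end{defi}

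\begin{lem}
The quantum period, if it exists, is unique and depends only on $(H_j)$ and $D$.
\end{lem}
\begin{proof}
The elements of $\hT_1$ commute with $\Pi_D$, are fixed by $\tau_D$, and lie in both completions. So by Lemma~\ref{lem:normal} the choice of $U$ does not matter. By Lemma~\ref{lem:cont}, the difference of two periods commutes with all the $\tau_D(U^{-1}x^{\gamma}U)$. If it were non-zero, then its leading term would commute with all the $x^{\gamma}$ for $\gamma\in\Gamma$. It would then be central, which is excluded.
\end{proof}

\section{Tilting and wall-crossing}\label{sec:wall}

\subsection{The abelian category $\bB$}
Call $M\in\aA$ semistable if the slope $\theta/d$ of each non-zero submodule is at least that of $M$. Let $\aA_-$ and $\aA_+$ be the extension closures of the semistable modules with $\theta<0$ and with $\theta\ge0$, respectively. Tilting gives a heart
\begin{align*}
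\bB=\langle\aA_+,\aA_-[-1]\rangle\subset\dD,
\end{align*}
in which $\aA_+$ is a torsion class with $\aA_+^{\perp}=\aA_-[-1]$. We have $\theta\ge0$ on $\bB$. The HN filtrations in $\aA$ give HN filtrations in $\bB$ for the slope
\begin{align*}
\nu=d/\theta\in(-\infty,\infty].
\end{align*}
The $\nu$-semistable objects are the semistable modules in $\aA_+$ and the shifts of those in $\aA_-$.

The subcategory $\bB_0\subset\aA_+$ of objects with $\theta=0$ has finite length, and the $\oO_x$ for $x\in X_p$ are simple objects of it. The category $\bB$ is noetherian. Indeed $\theta$ becomes constant along an ascending chain of subobjects, and every object has a largest subobject in $\bB_0$.

The next lemma is an adaptation of~\cite[Lemma~10.1]{Bri}.

\begin{lem}\label{lem:tilt}
Let $E\in\bB$. Then $\hH^i(E)=0$ for $i\ne-1,0$, and $\hH^{-1}(E)$ is zero or pure of dimension two. If $E\in\bB_0$, then $\hH^0(E)$ is zero dimensional.
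\end{lem}
\begin{proof}
After dividing $E$ by its largest subobject which is a zero dimensional sheaf, we may assume that $\Hom(\oO_x,E)=0$ for all $x$. By Serre duality, $\Ext^i(E,\oO_x)=0$ unless $0\le i\le2$. So $E$ is locally a complex $E^{-2}\to E^{-1}\to E^0$ of vector bundles. Its cohomology sheaves are torsion, so the first map is injective. The cokernel of that map has projective dimension at most one, and hence no associated points of codimension greater than one. This cokernel contains $\hH^{-1}(E)$. For the last assertion, note that a simple object of $\bB_0$ other than the $\oO_x$ has no map to any $\oO_x$. So its $\hH^0$ vanishes.
\end{proof}

It follows that $\bB=\langle\fF[1],\tT\rangle$ for a torsion pair $(\tT,\fF)$ in $\Coh_p$, and that $\Coh_{\le1}\subset\tT$.

On pure two dimensional sheaves we use the slope $\mu=\theta/r$. By (\ref{eq:theta}) it differs from the usual slope for $\omega$ by a bounded amount, and it has HN filtrations. Non-zero objects of $\fF$ have $\mu\le0$. By Lemma~\ref{lem:tilt}, pure two dimensional objects of $\tT$ have $\mu>0$. Hence a $\mu$-semistable sheaf lies in $\tT$ if $\mu>0$, and in $\fF$ if $\mu\le0$.

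\subsection{Boundedness}
The following lemma replaces the Bogomolov inequality on $\mathbb{P}^2$ used in~\cite{Tod}.

\begin{lem}\label{lem:bog}
For each $c$ there is $b>0$ such that every $\mu$-semistable sheaf $G\in\Coh_p$ with $\lvert\theta(G)\rvert\le c$ satisfies $d(G)\le b$.
\end{lem}
\begin{proof}
Choose $\varepsilon>0$ such that, for $\lvert t\rvert<\varepsilon$, the functions $\theta-tr$ and $\theta$ have the same sign on every $0<\gamma<\delta$. Suppose that $\lvert\mu(G)\rvert<\varepsilon$. Then the $\oO_x$ are stable for $\theta'=\theta-\mu(G)r$, so the previous subsection applies to a multiple of $\theta'$. The sheaf $G$ is semistable of slope zero for $\theta'/r$. Thus $G[1]$ lies in the category $\bB_0$ defined by $\theta'$, which is contained in $\aA$. So $d(G)<0$.

Otherwise $r(G)\le c/\varepsilon$, and $G$ is a sheaf on a fixed thickening of $X_p$. The pure sheaf $V^{\vee}\otimes G$ has bounded multiplicity, and its maximal and minimal slopes are bounded. The Le Potier-Simpson estimate~\cite[Section~3.3]{HL} bounds $h^0$ of a pure sheaf in terms of its multiplicity and maximal slope. We apply it to $V^{\vee}\otimes G$ and to its dual. This bounds $h^0+h^2$, and hence $d(G)$.
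\end{proof}

\begin{lem}\label{lem:slope}
Let $b$ and $c$ be as above, and let $E\in\bB$ be $\nu$-semistable with $0<\theta(E)\le c$. If $\nu(E)>b$, then $\hH^0(E)\in\gG_{\oO}$. If $\nu(E)<-b$, then $\hH^{-1}(E)=0$.
\end{lem}
\begin{proof}
Suppose that $\hH^0(E)$ is two dimensional. Its last $\mu$-HN factor $G$ is a quotient of $E$ in $\bB$, with $0<\theta(G)\le c$. So $\nu(E)\le\nu(G)\le b$. Hence if $\nu(E)>b$, then $\hH^0(E)\in\Coh_{\le1}$. Its non-zero quotient sheaves are quotients of $E$ in $\bB$, so they have $d>0$.

Suppose that $\hH^{-1}(E)\ne0$, and let $G$ be its first $\mu$-HN factor. Then $G[1]$ is a subobject of $E$. It does not lie in $\bB_0$, so $0<\theta(G[1])\le c$. Therefore $\nu(E)\ge\nu(G[1])\ge-b$.
\end{proof}

For $L\in\Pic(X)$ we define a torsion class
\begin{align*}
\pP_L=\{E\in\bB : \hH^0(E)\in\gG_L\}.
\end{align*}
It contains $\bB_0$ and $\fF[1]$, and $\pP_L^{\perp}$ consists of the sheaves in $\tT$ which have no non-zero subsheaf in $\gG_L$. The corresponding t-structure of $\dD$ has aisle
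\begin{align}\label{eq:aisle}
\langle\pP_L,\ \bB[k] : k>0\rangle=\langle\gG_L,\ \Coh_p[k] : k>0\rangle.
\end{align}
Note that the right hand side does not involve $\bB$.

\begin{defi}
Let $\pP$ and $\pP'$ be torsion classes of $\bB$ which contain $\bB_0$. Put
\begin{align*}
\pP''=\pP\cap\pP', \qquad \uU=\pP\cap(\pP'')^{\perp}, \qquad \uU'=\pP'\cap(\pP'')^{\perp}.
\end{align*}
We call $\pP$ and $\pP'$ \emph{close} if $\uU$ and $\uU'$ are $\theta$-bounded. We then set $U(\pP,\pP')=I(\uU)^{-1}I(\uU')$.
\end{defi}

Non-zero objects of $(\pP'')^{\perp}$ have $\theta>0$, so $U(\pP,\pP')$ has leading term $1$. For the pair $(\pP_{\oO},\pP_L)$, the categories $\uU$ and $\uU'$ are those of (\ref{eq:UL}). So this pair is close, and $U(\pP_{\oO},\pP_L)=T_L$.

\begin{prop}\label{prop:close}
The torsion classes $\aA_+$ and $\pP_{\oO}$ are close.
\end{prop}
\begin{proof}
Let $E$ be an object of $\uU$ or $\uU'$ with $\theta(E)\le c$. It has no non-zero subobject in $\pP''$, and in particular none in $\bB_0$. If its first HN factor had $\nu>b$, then that factor would lie in $\pP''$ by Lemma~\ref{lem:slope}. So all the HN slopes are at most $b$.

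If $E\in\aA_+$, then the HN slopes are positive. If $E\in\pP_{\oO}$, then the last HN factor lies in $\pP_{\oO}$. If that factor had $\nu<-b$, then by Lemma~\ref{lem:slope} it would be a sheaf in $\gG_{\oO}$, and so would have $d>0$. This is a contradiction.

So all the HN slopes lie in $[-b,b]$, and $E$ is built from modules of total dimension at most $bc$. Such objects form a bounded family. The same bounds hold for the subobjects in $\pP''$ of an object with these slopes, so the conditions defining $\uU$ and $\uU'$ are constructible.
\end{proof}

From now on we write
\begin{align*}
U=U(\aA_+,\pP_{\oO}).
\end{align*}
This series has finitely many terms in each $\theta$-degree. So we may set $x^{\delta}=1$, and we denote the resulting element of $\hT$ by the same letter.

\subsection{Wall-crossing formula}
Suppose that $\dD$ is contained in a larger 3-Calabi-Yau category of one of our two kinds.

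\begin{defi}\label{def:frame}
A \emph{framing} consists of a heart $\widetilde{\bB}$ which contains $\bB$ as a Serre subcategory, and a class of objects $\eE\subset\widetilde{\bB}$, with the following properties.
\begin{enumerate}
\item[(a)] If one outer term of a short exact sequence lies in $\bB$, then the other outer term lies in $\eE$ if and only if the middle term does.
\item[(b)] The objects of $\eE$ have classes in a coset $e+\Gamma$, additively in these sequences. With $\theta(e)=0$, we have $\theta\ge0$ on $\eE$.
\item[(c)] The class $\eE$ has an orientation which is compatible, in these sequences, with that of $\dD$.
\end{enumerate}
For a torsion class $\pP\subset\bB$, we set
\begin{align*}
\zZ(\pP)=\{E\in\eE : \Hom(\pP,E)=\Hom(E,\pP^{\perp})=0\}.
\end{align*}
\end{defi}

Equivalently, $E$ has no non-zero subobject in $\pP$ and no non-zero quotient in $\pP^{\perp}$. We call a subclass of $\eE$ \emph{$\theta$-bounded modulo $\delta$} if its members with $\theta\le c$ have finitely many classes modulo $\Z\delta$, and the members of each class form a bounded constructible family.

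\begin{prop}\label{prop:wcf}
Let $\pP$ and $\pP'$ be close. If $\zZ(\pP)$ is $\theta$-bounded, or $\theta$-bounded modulo $\delta$, then $\zZ(\pP')$ has the same property, and
\begin{align*}
I(\zZ(\pP'))=U(\pP,\pP')^{-1}\,I(\zZ(\pP))\,U(\pP,\pP').
\end{align*}
\end{prop}
\begin{proof}
Let $\yY\subset\eE$ consist of the objects with no non-zero subobject in $\pP''$ and no non-zero quotient in $\pP^{\perp}$. It contains $\zZ(\pP)$ and $\zZ(\pP'')$, and is closed under extensions by $\uU$ on either side. Let $E\in\yY$.

The subobjects of $E$ in $\pP$ lie in $\uU$ and have $\theta\le\theta(E)$. So they have finitely many classes. Choose one, $A$, for which $(\theta,d)$ is lexicographically largest. Every non-zero object of $\bB$ has $(\theta,d)>(0,0)$. Hence $E/A$ has no non-zero subobject in $\pP$, and $E/A\in\zZ(\pP)$.

The quotients of $E$ in $(\pP'')^{\perp}$ have no map to $\pP^{\perp}$, so they also lie in $\uU$. Choose one with largest $\theta$. Non-zero objects of $(\pP'')^{\perp}$ have $\theta>0$, so the kernel lies in $\zZ(\pP'')$.

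Both decompositions are unique, because $\Hom(\uU,\zZ(\pP))$ and $\Hom(\zZ(\pP''),\uU)$ vanish. Thus the maps
\begin{align*}
\uU\ast\zZ(\pP)\longrightarrow\yY\longleftarrow\zZ(\pP'')\ast\uU
\end{align*}
are equivalences on points. If one of $\zZ(\pP)$ and $\zZ(\pP'')$ has either boundedness property, then so does $\yY$. The other is cut out in $\yY$ by the vanishing of maps to or from a bounded family, so it has the property too. Theorem~\ref{thm:KS} now gives $I(\uU)I(\zZ(\pP))=I(\zZ(\pP''))I(\uU)$. The same identity holds for $\pP'$ and $\uU'$, and we eliminate $I(\zZ(\pP''))$.
\end{proof}

\section{Comparison of quantum periods and curve counts}\label{sec:comp}

\subsection{Framing by a curve}
Let $(X',C)$ be a test curve. In the category of sheaves on $X'$ supported on $X_p\cup C$, the subcategory $\fF$ is a torsion free class. The torsion class consists of the sheaves whose largest pure two dimensional quotient lies in $\tT$. Let $\widetilde{\bB}$ be the tilt which contains $\fF[1]$. Restriction to $X'\setminus X_p$ is exact on $\widetilde{\bB}$, with kernel $\bB$. Let $\eE\subset\widetilde{\bB}$ consist of the objects which restrict to a line bundle on $C\setminus X_p$.

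For $E\in\eE$, let $E^h$ be the quotient of $\hH^0(E)|_C$ by its torsion. It is a line bundle on $C$, and we have a triangle
\begin{align}\label{eq:hv}
E^v\to E\to E^h, \qquad E^v\in\dD.
\end{align}
We assign to $E$ the class $e+[E^v]+(\deg E^h)\delta$, where $e$ stands for $\oO_C$.

\begin{lem}\label{lem:curveframe}
The pair $(\widetilde{\bB},\eE)$ is a framing.
\end{lem}
\begin{proof}
Condition (a) of Definition~\ref{def:frame} is clear. For (b), let $G\in\tT$ be the largest pure two dimensional quotient of $\hH^0(E)$. The map $\hH^0(E^v)\to G$ has kernel in $\Coh_{\le1}$. Its cokernel is a quotient of $E^h$ supported on $X_p$, so it is zero dimensional. Hence $\theta(\hH^0(E^v))\ge\theta(G)\ge0$. Since $\hH^{-1}(E^v)=\hH^{-1}(E)$ lies in $\fF$, we get $\theta(E)\ge0$.

We turn to (c). Near a line bundle on $C$, the stack $\mM$ is the relative Picard stack over the Hilbert scheme. It is smooth by Definition~\ref{def:test}~(b). We orient line bundles on $C$ by the canonical bundle of $\mM$, and we orient $E\in\eE$ so that (\ref{eq:hv}) is compatible.

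In a sequence $A\to E\to E'$ with $A\in\bB$ we have $E^h=E'^h$, so compatibility follows from compatibility in $\dD$. In a sequence $E'\to E\to A$ we have $E'^h=E^h(-Z)$, for an effective divisor $Z$ supported on $C\cap X_p$. By compatibility in $\dD$, it is enough to treat the sequences
\begin{align*}
0\to L(-Z)\to L\to L|_Z\to0,
\end{align*}
where $Z$ is fixed and $L$ moves in a component of $\Pic(C)$. The local $\Ext$ sheaves between the three terms do not depend on $L$. So all the determinant lines involved, and their chosen square roots, are trivial line bundles on this component. The component is projective, so the isomorphism in question is a constant and has a square root.
\end{proof}

\begin{prop}\label{prop:lattice}
The objects of $\zZ(\aA_+)$ have finitely many classes modulo $\Z\delta$, and those of each class form a bounded constructible family. They have only scalar endomorphisms.
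\end{prop}
\begin{proof}
Let $E\in\zZ(\aA_+)$. Since $\aA_+\subset\bB$ and $\aA_-\subset\bB[1]$, we have
\begin{align}\label{eq:pure}
\Hom(S_i[k],E)=0 \quad (k\ge0), \qquad \Hom(E,S_i[k])=0 \quad (k<0).
\end{align}
Conversely, these constructible conditions characterize $\zZ(\aA_+)$ in $\eE$. Let $M$ be the localization of $\RHom(V,E|_X)$ at $p$. Its cohomology in non-zero degrees has finite length. So (\ref{eq:pure}) says that $M$ is a $\Lambda_p$-module with no non-zero submodule of finite length.

Let $O$ be the semi-local ring of $C$ at $C\cap X_p$, and let $K$ be its fraction field. Let $M^0$ be the module associated with $\oO_C$. It is free over $O$, and $M$ embeds in $M^0\otimes K$. By Definition~\ref{def:test}~(a), the map $\Lambda_p\to\End_O(M^0)$ has a cokernel of finite length. So its image contains $t\End_O(M^0)$ for some non-zero $t\in O$, which does not depend on $E$. The lattice $M'=\End_O(M^0)M$ is stable under a full matrix algebra. Hence $M'=t'M^0$ for some $t'\in K^{\ast}$, and
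\begin{align*}
tM'\subset M\subset M'.
\end{align*}
The module $M/tM'$ lies in $\aA$, and its length is at most that of $M^0/tM^0$. The fiber of $E\to M/tM'$ is a line bundle on $C$. So $E$ is an extension of a module of bounded length by a line bundle on $C$. This proves the finiteness statements.

If an endomorphism of $E$ vanishes at the generic point of $C$, then its image lies in $\bB$. The image lies in $\aA_+$ as a quotient of $E$, and in $\aA_+^{\perp}$ as a subobject, so it is zero. Thus $\End(E)$ is a finite dimensional subalgebra of $K$, and equals $\C$.
\end{proof}

So the objects of $\zZ(\aA_+)$ are torsion free $\Lambda$-modules of rank one over the curve, near $p$, and line bundles on $C$ elsewhere.

\begin{lem}\label{lem:large}
The objects of $\zZ(\pP_{\oO})$ are pure one dimensional sheaves. Those with $\theta=0$ are exactly the line bundles on $C$.
\end{lem}
\begin{proof}
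We have $\fF[1]\subset\pP_{\oO}$, so $E\in\zZ(\pP_{\oO})$ is a sheaf. Its largest pure two dimensional quotient lies in $\pP_{\oO}^{\perp}$, so it vanishes. The zero dimensional sheaves on $X_p$ lie in $\pP_{\oO}$, so $E$ is pure. Hence $E^v$ is zero or pure of dimension one, and $\theta(E)=0$ only if $E^v=0$. Conversely, a line bundle on $C$ receives no map from $\bB$. It has no map to $\pP_{\oO}^{\perp}$ either, since the image would be zero dimensional.
\end{proof}

\subsection{The Hamiltonians}
Let $m>0$ be the degree on $C$ of the line bundle in Definition~\ref{def:test}~(c). Tensoring by it is the identity on $\dD$, preserves the orientation of $\eE$, and shifts classes by $m\delta$. So the coefficients of $I(\zZ(\aA_+))$ and $I(\zZ(\pP_{\oO}))$ are periodic under $m\delta$.

Given a periodic series, we choose one class in each orbit of $\Z m\delta$, sum the corresponding terms, multiply by $y-y^{-1}$, and set $x^{\delta}=1$. This operation commutes with left and right multiplication by the $\theta$-completed quantum torus of $\Gamma$. Let $H_C$ be its value on $I(\zZ(\aA_+))$, and put $H_j=H_{C_j}$.

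\begin{thm}\label{thm:ham}
Each $H_j$ is an element of $\T$ with coefficients in $\Z[y^{\pm1}]$, and its leading term is a non-zero multiple of $x^{e_j}$. The series $U$ is a normal form of $(H_j)$. In particular the $H_j$ commute, and are algebraically independent over the center of $\T$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:lattice}, $H_j$ has finitely many terms. All the stabilizers are $\C^{\ast}$, so its coefficients are Laurent polynomials in $y$.

By Propositions~\ref{prop:close} and~\ref{prop:wcf}, the series $U^{-1}H_jU$ is obtained by the same operation from $I(\zZ(\pP_{\oO}))$. By Lemma~\ref{lem:large} it lies in $\hT_1$, and its part of degree zero comes from line bundles on $C_j$. Up to a power of $y$, that part is $mx^{e_j}$ times the weight polynomial of the Jacobian of $C_j$. It is non-zero, so it is the leading term of both $U^{-1}H_jU$ and $H_j$. The series $U$ does not depend on $j$, and we conclude by Lemma~\ref{lem:normal}.
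\end{proof}

\begin{exam}\label{exam:P2}
Let $X=\omega_{\mathbb{P}^2}$ and $Y=\C^3/\Z_3$. Compactify $X$ to a $\mathbb{P}^1$-bundle, and let $C$ be a fiber. Blowing up its point at infinity and removing the poles of $\Omega$ gives a test curve, with normal bundle $\oO(-1)^{\oplus2}$ and $m=1$. On the orbifold side, $C$ is a projective line with one $\Z_3$-point. The objects of $\zZ(\aA_+)$ are the line bundles on it, and they are spherical. Let $S_0$ and $S_1$ be the first two composition factors of $\oO_x$ for $x\in\mathbb{P}^2$. Then
\begin{align*}
H=x^{e}+x^{e+[S_0]}+x^{e+[S_0]+[S_1]}.
\end{align*}
In cyclic order, consecutive exponents have pairing $1$, and their sum is central. This is the quantum mirror curve of local $\mathbb{P}^2$ used in~\cite{ACDKV}.
\end{exam}

\subsection{Framing by a projective module}
Let $P=\bigoplus V_i^{\oplus m_i}$. We add to $Q$ a vertex $\infty$, and $m_i$ arrows between $\infty$ and each $i$. We keep the potential $W$. The arrows are directed so that the new simple module $S_{\infty}$ satisfies
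\begin{align*}
\Ext^1(S_{\infty},S_i)=\C^{m_i}, \qquad \Ext^1(S_i,S_{\infty})=0.
\end{align*}
The object $S_{\infty}$ is spherical. Let $\Xi$ be the new Ginzburg algebra, and let $\widetilde{\dD}$ be the triangulated category generated by its vertex simples. Its Grothendieck group is $\Gamma\oplus\Z e$, where $e=[S_{\infty}]$.

We recall some facts from~\cite{Kel}. The algebra $\Xi$ is homologically smooth and 3-Calabi-Yau. Let $P_{\infty}$ be its projective module at $\infty$, and put $E_{\infty}=\RHom(P_{\infty},E)$. The derived category of $\Lambda$ is the full subcategory of $D(\Xi)$ on which $E_{\infty}=0$. The inclusion has a left adjoint $i^{\ast}$, and there are triangles
\begin{align}\label{eq:rec}
J(E)\to E\to i^{\ast}E,
\end{align}
in which $J(E)$ lies in the localizing subcategory generated by $P_{\infty}$. The functor $J$ vanishes on $\dD$. The standard resolution of $S_{\infty}$ shows that $i^{\ast}S_{\infty}=P[1]$.

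An object $A\in\dD$ is perfect over $\Xi$, and $\RHom(A,P_{\infty})=0$ by duality. Therefore
\begin{align}\label{eq:orth}
\RHom(A,J(E))=0, \qquad \RHom(A,E)\cong\RHom(A,i^{\ast}E).
\end{align}

Let $D$ be a compact effective divisor. By (\ref{eq:orth}), the connecting map $P(D)|_D\to P[1]$ lifts to a map $P(D)|_D\to S_{\infty}$. Let $S_{\infty}^D$ be the cone of the lift. Then $i^{\ast}S_{\infty}^D=P(D)[1]$.

\begin{lem}\label{lem:sph}
The object $S_{\infty}^D$ is spherical. The objects $S_{\infty}^D$ and $S_i(D)$ are the simple objects of a heart of finite length in $\widetilde{\dD}$, and $\Ext^1(S_i(D),S_{\infty}^D)=0$.
\end{lem}
\begin{proof}
Put $J=J(S_{\infty})=J(S_{\infty}^D)$, and let $E$ be either $S_{\infty}$ or $S_{\infty}^D$. The triangle (\ref{eq:rec}) gives a triangle
\begin{align*}
\RHom(E,J)\to\RHom(E,E)\to\RHom_X(i^{\ast}E,i^{\ast}E).
\end{align*}
By (\ref{eq:orth}), the first term is the same for both choices of $E$. The last term is $\End(P)$, in degree zero. So $\Ext^k(E,E)$ is the same for both choices when $k\ge2$, and by Serre duality for all $k$. Thus $S_{\infty}^D$ is spherical.

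By adjunction, $\RHom(S_{\infty}^D,S_i(D))=\RHom(P[1],S_i)$ is concentrated in degree one. By duality, $\RHom(S_i(D),S_{\infty}^D)$ is concentrated in degree two. So the listed objects have no negative extensions, and no maps between them other than scalars. They generate $\widetilde{\dD}$, and hence their extension closure is a heart.
\end{proof}

Let $\widetilde{\aA}=\langle S_{\infty},\aA\rangle$. The subcategory $\aA_-$ is a torsion class in it. Let $\widetilde{\bB}$ be the tilt which contains $\aA_-[-1]$, and let $\eE$ consist of its objects with $E_{\infty}=\C$.

The functor $E\mapsto E_{\infty}$ is exact on $\widetilde{\bB}$ with kernel $\bB$. Since $\Ext^1(\aA,S_{\infty})=0$, each $E\in\eE$ has a filtration whose successive quotients are an object of $\aA_+$, the object $S_{\infty}$, and an object of $\aA_-[-1]$. So $\theta\ge0$ on $\eE$. With the orientation of $\widetilde{\dD}$ we obtain a framing, for which
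\begin{align}\label{eq:single}
\zZ(\aA_+)=\{S_{\infty}\}.
\end{align}

\subsection{Theta functions}
In this subsection we do not set $x^{\delta}=1$, because $x^{\delta}$ does not commute with $x^e$. We let $\tau_D$ act on $\Gamma\oplus\Z e$ by $\otimes\oO_X(D)$ on $\Gamma$, and by
\begin{align}\label{eq:taue}
\tau_D(e)=[S_{\infty}^D]=e-[P(D)|_D].
\end{align}
This is an isometry, since $i^{\ast}S_{\infty}^D=P(D)[1]$. Define
\begin{align*}
\Theta_P=U^{-1}x^eU, \qquad \Phi_D(a)=T_D\,\tau_D(a)\,T_D^{-1}.
\end{align*}
The map $\Phi_D$ is a ring isomorphism from the $\theta$-completion to the $\theta_D$-completion.

\begin{prop}\label{prop:theta}
The series $\Theta_P$ lies in both completions, and $\Phi_D(\Theta_P)=\Theta_P$.
\end{prop}
\begin{proof}
Put $L=\oO_X(D)$. We compute $I(\zZ(\pP_L))$ in two ways. First we apply Proposition~\ref{prop:wcf} to the pairs $(\aA_+,\pP_{\oO})$ and $(\pP_{\oO},\pP_L)$. By (\ref{eq:single}) we get
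\begin{align}\label{eq:first}
(y-y^{-1})\,I(\zZ(\pP_L))=T_D^{-1}\Theta_PT_D
\end{align}
in the $\theta$-completion.

Let $\dD^+$ be the aisle (\ref{eq:aisle}), and let $\dD^-$ be its right orthogonal in $\dD$. We claim that
\begin{align}\label{eq:intrinsic}
\zZ(\pP_L)=\{E\in\widetilde{\dD} : E_{\infty}\cong\C,\ \Hom(\dD^+,E)=\Hom(E,\dD^-)=0\}.
\end{align}
We only need to see that an object $E$ on the right lies in $\widetilde{\bB}$. Its $\widetilde{\bB}$-cohomology objects in non-zero degrees lie in $\bB$, because $E_{\infty}\cong\C$. A lowest one in negative degree would give a non-zero map from $\dD^+$ to $E$. A highest one in positive degree would give a non-zero map from $E$ to $\dD^-$. This proves the claim.

Now we tensor all the constructions of Section~\ref{sec:wall} by $L$. The data $\aA$, $\theta$, $\bB$, $\gG_{\oO}$ and $U$ become $\aA\otimes L$, $\theta_D$, $\bB\otimes L$, $\gG_L$ and $\tau_D(U)$. By Lemma~\ref{lem:sph}, the construction of the framing applies to these data in the same category $\widetilde{\dD}$, with $S_{\infty}^D$ in place of $S_{\infty}$. By (\ref{eq:aisle}), the torsion class $\pP_{\oO}\otimes L$ of $\bB\otimes L$ defines the same aisle $\dD^+$. So for the new framing, $\zZ(\pP_{\oO}\otimes L)$ is again the right hand side of (\ref{eq:intrinsic}). Since $S_{\infty}^D$ is spherical, Proposition~\ref{prop:wcf} gives
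\begin{align}\label{eq:second}
(y-y^{-1})\,I(\zZ(\pP_L))=\tau_D(U)^{-1}x^{\tau_D(e)}\tau_D(U)=\tau_D(\Theta_P)
\end{align}
in the $\theta_D$-completion.

The left hand sides of (\ref{eq:first}) and (\ref{eq:second}) are the same series, which therefore lies in both completions. The series $T_D^{\pm1}$ also lie in both, and the proposition follows.
\end{proof}

\subsection{The periods}
\begin{thm}\label{thm:period}
For every compact effective divisor $D$, the quantum period of $(H_j)$ along $D$ exists and equals $\partial_DF$.
\end{thm}
\begin{proof}
Let $\gamma\in\Gamma$. The $V_i$ generate $K(X)$, so the image of $\gamma$ in $K(X)$ is $[P]-[P']$, for two direct sums $P$ and $P'$ of the $V_i$. Let $e$ and $e'$ be the corresponding framing classes. The forms $\chi(e',-)$ and $\chi(e+\gamma,-)$ agree on $\Gamma$, so we identify $e'$ with $e+\gamma$. This is consistent with (\ref{eq:taue}), because in $\Gamma$ we have
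\begin{align*}
[P(D)|_D]-[P'(D)|_D]=\gamma\otimes[\oO_D(D)]=\tau_D(\gamma)-\gamma.
\end{align*}

Put $a=U^{-1}x^{\gamma}U$. By the definition of the theta functions,
\begin{align*}
\Theta_P\,a=y^{\chi(e,\gamma)}\Theta_{P'}
\end{align*}
in the $\theta$-completion. We apply $\Phi_D$ and use Proposition~\ref{prop:theta} for $P$ and for $P'$. This gives
\begin{align*}
\Theta_P\,\Phi_D(a)=y^{\chi(e,\gamma)}\Theta_{P'}
\end{align*}
in the $\theta_D$-completion.

Multiply both identities on the left by $x^{-e}$. All the exponents now lie in $\Gamma$, where $x^{\delta}$ is central, and we set $x^{\delta}=1$. The series $x^{-e}\Theta_P$ and $x^{-e}\Theta_{P'}$ become elements of $\hT\cap\hT^D$. The first has leading term $1$, so it is non-zero. Hence $\Phi_D(a)$ becomes the continuation of $a$. By (\ref{eq:TF}), it becomes
\begin{align*}
\exp(-\partial_DF)\,\tau_D(a)\exp(\partial_DF).
\end{align*}
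By Theorem~\ref{thm:ham}, $U$ is a normal form of $(H_j)$. The monomials of $\partial_DF$ have $\theta>0$, and they are non-central by (\ref{eq:RR}). So $\partial_DF$ satisfies Definition~\ref{def:period}.
\end{proof}

\end{document}
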